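\documentclass[10pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\CAT}{\mathrm{CAT}}
\DeclareMathOperator{\sd}{sd}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Embedding groups into acyclic relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
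We prove that every group $G$ of type $F$ embeds into an acyclic group of type $F$ that is hyperbolic relative to $G$, with the dimension going up by at most one. In particular, a hyperbolic group embeds into an acyclic hyperbolic group if and only if it is torsion-free. We deduce that the embedding theorem of Palmer and Wu for groups of type $F_n$ also holds for type $F$. The same construction gives a hyperbolic Kan--Thurston theorem: every finite connected complex has the homology of a finite aspherical complex, of no greater dimension, whose fundamental group is hyperbolic.
\end{abstract}
\maketitle

\section*{Introduction}

A group is \emph{acyclic} if its reduced integral homology vanishes. An acyclic group containing $G$ is the algebraic counterpart of a cone on $G$, and it was in this role that Kan and Thurston \cite{KT} used such groups to realise the homology of any connected space by an aspherical one. Since then, the cone has been made progressively smaller. Baumslag--Dyer--Heller \cite{BDH} showed that it can be finitely generated when $G$ is, and Baumslag--Dyer--Miller \cite{BDM} did the same for finite presentability; see also Bridson \cite{Bri}.

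A group is of \emph{type $F_n$} if it has a classifying space with finite $n$-skeleton, and of \emph{type $F$} if it has a finite classifying space. Palmer and Wu \cite{PW} proved that the labelled Thompson group $\V(G)$ is always acyclic. They concluded that a group of type $F_n$ is an undistorted subgroup of some acyclic group of type $F_n$ without proper finite-index subgroups. Since their paper appeared, Bartholdi--Mikhailov \cite{BM} (for type $F_n$) and OpenAI \cite{OAI} (for type $F_\infty$) have constructed groups containing every finitely presented group, and applying $\V(-)$ makes these acyclic too.

These host groups are large however small $G$ is. They contain Thompson's group $\V$, so they have torsion, have infinite cohomological dimension and contain $\bZ^k$ for all $k$. This leaves the following question.

\begin{ques}\label{ques}
Does every group of type $F$ embed into an acyclic group of type $F$? If the given group is hyperbolic, can the acyclic group be hyperbolic as well?
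\end{ques}

\subsection*{Groups of type $F$.}

Our main theorem answers both parts positively.

\begin{athm}\label{A}
Let $G$ be a group with a finite classifying space of dimension $d$. Then $G$ is a subgroup of an acyclic group $\Gamma$ that has a finite classifying space of dimension at most $d+1$ and is hyperbolic relative to $G$.
\end{athm}

In particular $G$ is malnormal and quasi-isometrically embedded in $\Gamma$. By allowing further peripheral subgroups, we obtain the full type $F$ version of the embedding theorem of \cite{PW}.

\begin{cor}\label{cor:nofinite}
Every group of type $F$ embeds quasi-isometrically, as a malnormal subgroup, into an acyclic group of type $F$ without proper finite-index subgroups.
\end{cor}

For hyperbolic groups we get a complete answer.

\begin{cor}\label{cor:hyp}
A hyperbolic group embeds into an acyclic hyperbolic group if and only if it is torsion-free, and in that case the image can be taken malnormal and quasiconvex. In particular, there are acyclic hyperbolic groups of arbitrarily large cohomological dimension.
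\end{cor}

\subsection*{A hyperbolic Kan--Thurston theorem.}

Theorem \ref{A} is the case of the next result in which $Y$ is the cone on a finite complex $X$.

\begin{athm}\label{B}
Let $Y$ be a connected simplicial complex and let $X$ be a non-empty connected aspherical subcomplex with finitely generated fundamental group $G$. Suppose that only finitely many simplices of $Y$ lie outside $X$, all of dimension at most $n$. Then there are an aspherical complex $T$, obtained from $X$ by adding finitely many cells of dimension at most $n$, and a map $t\colon T\to Y$ extending the identity of $X$, such that:
\begin{enumerate}
\item $t$ induces isomorphisms on homology for every local coefficient system on $Y$;
\item $G$ is a malnormal subgroup of $\pi_1T$, the group $\pi_1T$ is hyperbolic relative to $G$, and each of its finite subgroups is conjugate into $G$.
\end{enumerate}
\end{athm}

Taking $X$ to be a point gives the following.

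\begin{cor}\label{cor:KT}
Every finite connected complex $Y$ receives a homology equivalence, for all local coefficients on $Y$, from a finite aspherical complex of dimension at most $\dim Y$ with hyperbolic fundamental group.
\end{cor}

\begin{rem}
Finite aspherical models were constructed in \cite{BDH} and by Maunder \cite{Mau}, and locally $\CAT(0)$ cubical ones by Leary \cite{Lea}. From dimension three onwards these constructions use direct products of infinite groups, so the resulting groups are not hyperbolic. Januszkiewicz and \'Swi\k{a}tkowski \cite{JS} realised every finite connected homotopy type as the quotient of the classifying space for proper actions of a hyperbolic group. This prescribes the \emph{rational} homology of a hyperbolic group, but uses torsion. We have not found Corollary \ref{cor:KT}, or an answer to either part of Question \ref{ques}, in the literature.
\end{rem}

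Theorem \ref{B} also shows exactly how far Theorem \ref{A} extends beyond type $F$.

\begin{athm}\label{C}
For a finitely generated group $G$, the following are equivalent:
\begin{enumerate}
\item the abelian group $\bigoplus_i H_i(G;\bZ)$ is finitely generated;
\item $G$ is a malnormal subgroup of an acyclic group $\Gamma$ that is hyperbolic relative to $G$ and whose finite subgroups are all conjugate into $G$.
\end{enumerate}
If these hold and $G$ is of type $F_n$, where $1\leq n\leq\infty$, then $\Gamma$ can be chosen of type $F_n$.
\end{athm}

\begin{rem}
Unlike $G\mapsto \V(G)$, our construction is not functorial, and it does not replace \cite{PW} for groups that fail condition (1). We do not claim that $T$ carries a locally $\CAT(-1)$ metric. The bound $d+1$ in Theorem \ref{A} is sharp for $d=1$; we do not know whether it is sharp for larger $d$.
\end{rem}

\subsection*{Strategy and outline.}

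As in \cite{BDH,Mau}, we replace cells by acyclic aspherical complexes, one dimension at a time. We leave the given aspherical complex untouched, in the spirit of relative hyperbolisation \cite{DJW,Bel}. The inductive step is to fill a certain aspherical homology $d$-sphere $\Sigma$, and this is where the earlier constructions use products.

We use a counting argument instead. If $P$ is a $d$-complex, then coning off its $(d-1)$-skeleton with the cells already available leaves one homology class for each $d$-simplex of $P$, carried by a copy of $\Sigma$. We build a $d$-complex $P$ containing a malnormal family of copies of $\Sigma$ that \emph{greatly outnumber its $d$-simplices}. Each leftover class can then be cancelled against its own private collection of these copies, and the resulting graph of groups is acylindrical.

We collect the tools in \S\ref{s:background}. The complex $P$ comes from \S\ref{s:overlap}, cones are treated in \S\ref{s:cones}, the inductive step is in \S\ref{s:sphere}, and the results above are deduced in \S\ref{s:proofs}.

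\section{Background on negative curvature}\label{s:background}

Complexes are simplicial and are subdivided when necessary; $\sd$ denotes barycentric subdivision. We glue along piecewise linear embeddings of finite complexes, using a simplicial mapping cylinder if the given map is not an embedding. We often use Whitehead's theorem that a graph of aspherical complexes with $\pi_1$-injective edge maps is aspherical, and that its vertex spaces are $\pi_1$-injective. Homology is integral unless stated otherwise.

\subsection{Relatively hyperbolic groups.}

A graph is \emph{fine} if each edge lies in only finitely many circuits of each length. Following \cite{Bow}, a group $\Gamma$ is \emph{hyperbolic relative to} the \emph{peripheral} subgroups $H_1,\dots,H_m$ if it acts on a connected fine hyperbolic graph with finite edge stabilisers and finitely many orbits of edges, so that the infinite $H_i$ are the stabilisers of representatives of the orbits of vertices with infinite stabiliser. A family $(H_i)$ of subgroups is \emph{malnormal} if $H_i\cap gH_jg^{-1}\neq1$ implies $i=j$ and $g\in H_i$.

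\begin{thm}\label{facts}
Let all groups below be finitely generated and all families finite.
\begin{enumerate}
\item \textup{\cite{Osi}} Peripheral subgroups are undistorted. In a torsion-free group they form a malnormal family.
\item \textup{\cite[Corollary 1.14]{DS}} A peripheral subgroup that is itself hyperbolic relative to a family may be replaced by that family. In particular, hyperbolic peripheral subgroups may be discarded.
\item \textup{\cite[Theorem 0.1]{Dah}} If $K$ is hyperbolic relative to $S,K_1,\dots,K_m$ and $S$ embeds into $\Gamma$, then $\Gamma*_SK$ is hyperbolic relative to $\Gamma,K_1,\dots,K_m$. A free product is hyperbolic relative to its factors.
\item \textup{\cite[Theorem 7.11]{Bow}} A hyperbolic group is hyperbolic relative to any malnormal family of quasiconvex subgroups.
\item \textup{\cite{BF,Kap}} Consider a finite graph of hyperbolic groups whose edge monomorphisms are quasi-isometric embeddings. Suppose that, for some $k$, segments of length $k$ in the Bass--Serre tree have trivial pointwise stabilisers. Then its fundamental group is hyperbolic and the vertex groups are quasiconvex.
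\end{enumerate}
\end{thm}

\subsection{Large simplicial complexes.}

For $k\geq6$, a complex is \emph{$k$-large} if it is flag and has no induced cycle of length $\ell$ with $4\leq\ell<k$. Januszkiewicz and \'Swi\k{a}tkowski proved the following \cite[Proposition 19.1]{JS}. Given $k$, a simplex, and a finite group for each of its codimension one faces, there is a developable simplex of finite groups, with the given groups on these faces and the trivial group on the top face, whose development has $k$-large links. We take the simplex with vertex set $E\sqcup\{0\}$, put $\bZ/q$ on each codimension one face, and pass to the link of a vertex of type $0$. This gives the form that we need.

\begin{thm}[\cite{JS}]\label{JS}
Let $E$ be a non-empty finite set, $q\geq2$ and $k\geq6$. There is a finite $k$-large complex $D$, each of whose vertices has a \emph{type} in $E$, such that:
\begin{enumerate}
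\item each maximal simplex, or \emph{chamber}, has exactly one vertex of each type;
\item each codimension one face of a chamber lies in exactly $q$ chambers.
\end{enumerate}
\end{thm}

A full subcomplex of $D$ with fewer than $k$ vertices is the flag complex of a chordal graph. It therefore has a \emph{clique tree} \cite{Gav}: a tree whose nodes are its maximal simplices, such that the nodes containing any given simplex span a subtree.

\subsection{Examples.}

\begin{ex}\label{ex:A}
Write $[x,y]=xyx^{-1}y^{-1}$ and fix for the rest of the paper the group
\[
A=\Bigl\langle a,b \Bigm| a\prod_{i=101}^{200}[a^i,b^i],\ \ b\prod_{i=301}^{400}[b^i,a^i]\Bigr\rangle .
\]
No pair of consecutive syllables occurs twice among the cyclic relators and their inverses. So a piece has at most three syllables and length at most $1200$, whereas the relators have length greater than $40000$. Thus the presentation is $C'(1/6)$. Its exponent sum matrix is the identity, so the relators are not proper powers. It follows that the presentation complex is acyclic and aspherical, that $A$ is torsion-free and hyperbolic, and that $a\neq1$.
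\end{ex}

\begin{ex}\label{ex:cone}
Let $X$ be a finite flag complex. Metrise the simplicial cone $o*X$ by making each $o*\sigma$ a hyperbolic simplex whose edges at $o$ are pairwise orthogonal and of length $1$. We claim that $o*X$ is $\CAT(-1)$ and that its simplices are convex.

Give $X$ the all-right spherical metric. The infinite Euclidean and hyperbolic cones on $X$ are respectively $\CAT(0)$ and $\CAT(-1)$ \cite[II.3.14, II.5.18]{BH}. The Euclidean cone is a union of orthants, with a coordinate $x_v\geq0$ for each vertex $v$. Setting some coordinates to zero is a $1$-Lipschitz retraction, so its image is convex. Hence each orthant is convex, and each $x_v$, being the distance to the convex set $\{x_v=0\}$, is a convex function. The radial map $r\mapsto\tanh r$ identifies the hyperbolic cone with the open unit ball of the Euclidean cone. It takes geodesic segments to geodesic segments, by the Klein model and \cite[I.5.10]{BH}. It takes $o*X$ to the convex set $\{\sum_vx_v\leq\tanh1\}$, which proves the claim.
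\end{ex}

\section{Constructing acyclic overgroups}

\subsection{Overlapping copies of a complex}\label{s:overlap}

The following proposition packs many copies of a complex into few simplices, while keeping their fundamental groups independent.

\begin{prop}\label{overlap}
Let $X$ be a finite connected aspherical flag complex of dimension $d\geq1$, and let $q\geq2$. There are a finite connected aspherical complex $P=X_1\cup\dots\cup X_m$ and a simplicial map $P\to X$, restricting to an isomorphism on each subcomplex $X_i$, such that:
\begin{enumerate}
\item each $d$-simplex of $P$ lies in $X_i$ for exactly $q$ values of $i$;
\item $\pi_1P$ is hyperbolic relative to $\pi_1X_1,\dots,\pi_1X_m$.
\end{enumerate}
In particular, if $X$ has $N$ simplices of dimension $d$, then $P$ has $mN/q$.
\end{prop}

\subsubsection*{The construction.}
By \cite[I.7.28--I.7.30]{BH} there is a number $L$, depending only on $d$, with the following property: in any complex of dimension at most $d+1$ built from the simplices of Example \ref{ex:cone}, a geodesic of length at most $1$ lies in a union of at most $L$ simplices.

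Let $E$ be the set of $d$-simplices of $X$, and take $D$ from Theorem \ref{JS} with $k>3L|E|$. For a vertex $v$ of $X$, put $E_v=\{e\in E\mid v\notin e\}$. For a chamber $\gamma$ of $D$, let $\gamma_v$ be its (possibly empty) face of type $E_v$. Let $X_\gamma$ be the copy of $X$ in which $v$ is renamed $(v,\gamma_v)$, and set
\[
P=\bigcup_\gamma X_\gamma,\qquad K=\bigcup_\gamma o_\gamma*X_\gamma ,
\]
where the $o_\gamma$ are distinct new vertices. Metrise $K$ as in Example \ref{ex:cone}. The next lemma adapts the method of \cite[\S14]{JS} for passing from largeness to a curvature bound.

\begin{lem}\label{curv}
The complex $K$ is locally $\CAT(-1)$.
\end{lem}
\begin{proof}
It suffices to verify the $\CAT(-1)$ inequality for a geodesic triangle with sides of length at most $1$. Such a triangle lies in $K_0=\bigcup_{\gamma\in\Omega}o_\gamma*X_\gamma$ for a set $\Omega$ of at most $3L$ chambers. The full subcomplex of $D$ on the vertices of these chambers has fewer than $k$ vertices. Choose a clique tree for it; the members of $\Omega$ are among the nodes.

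Take one copy of $o*X$ for each node $\mu$. If $\mu$ and $\mu'$ are adjacent, consider the vertices $v$ of $X$ for which $E_v$ is contained in the type of $\mu\cap\mu'$. That type omits some $e\in E$, so all these vertices belong to $e$ and span a possibly empty simplex. Glue the two copies along this simplex by the identity. Call the result $Z$. Its components are $\CAT(-1)$ by Example \ref{ex:cone} and the gluing theorem \cite[II.11.1]{BH}.

Choose a chamber $\gamma(\mu)\supseteq\mu$ for each node, and map the corresponding copy of $o*X$ to $o_{\gamma(\mu)}*X_{\gamma(\mu)}$. This respects the gluings, since $\gamma(\mu)_v=\gamma(\mu')_v$ whenever $E_v$ is contained in the type of $\mu\cap\mu'$. We obtain a map $p\colon Z\to K$ that is $1$-Lipschitz on each component.

Conversely, suppose that $\gamma,\gamma'\in\Omega$ and $\gamma_v=\gamma'_v$. Every node on the path from $\gamma$ to $\gamma'$ contains $\gamma_v$, so $v$ belongs to every gluing simplex along that path. Hence any simplex shared by $X_\gamma$ and $X_{\gamma'}$ is also shared by the corresponding copies in $Z$. So $p$ has a simplicial section $s\colon K_0\to Z$.

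Since $s$ preserves lengths of paths and $p$ does not increase distances, $s$ takes our triangle to a geodesic triangle with the same side lengths. For points $x,y$ of the triangle we have $d_K(x,y)\leq d_Z(sx,sy)$, and the latter is at most the comparison distance.
\end{proof}

\begin{proof}[Proof of Proposition \ref{overlap}]
Define $P\to X$ by $(v,\gamma_v)\mapsto v$. For $e\in E$ we have $\bigcup_{v\in e}E_v=E\smallsetminus\{e\}$. So the copies of $e$ in $X_\gamma$ and $X_{\gamma'}$ agree exactly when $\gamma$ and $\gamma'$ share their face of type $E\smallsetminus\{e\}$. This proves (1). Replace $P$ by one of its components, which preserves (1).

Each $X_\gamma$ is a retract of $P$, so the components of its preimage in the universal cover $\widetilde P$ are copies of $\widetilde X$. Form $\widehat P$ by coning off each such component, for each $\gamma$, and metrise the cones as before. This complex is simply connected and has finitely many shapes. The link of a vertex of $\widetilde P$ is isometric to the corresponding link in $K$, and the link of a cone point is the all-right flag complex $\widetilde X$. By Lemma \ref{curv} and \cite[II.5.2, II.5.4]{BH}, the complex $\widehat P$ is $\CAT(-1)$ and hence contractible. We have only coned off contractible subcomplexes, so $\widetilde P\simeq\widehat P$. Thus $P$ is aspherical.

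The group $\pi_1P$ acts on the $1$-skeleton of $\widehat P$ with trivial edge stabilisers and finitely many orbits of edges. It acts freely on $\widetilde P$, and the orbits of cone points have stabilisers $\pi_1X_\gamma$. This graph is quasi-isometric to $\widehat P$ \cite[I.7.45]{BH}, so it is hyperbolic. It remains to prove that it is fine, which we do by the usual isoperimetric argument (cf.\ \cite{Bow}).

Let $c$ be a circuit of length $\ell$. Coning $c$ geodesically to one of its points gives a singular disc whose Lipschitz constant is bounded in terms of $\ell$. The cover of $\widehat P$ by open stars of vertices has a positive Lebesgue number, because barycentric coordinates are uniformly Lipschitz. By simplicial approximation, $c$ is the mod $2$ boundary of a set of at most $f(\ell)$ triangles, where $f(\ell)$ is independent of $c$. Divide this set into classes that are connected through shared edges. The boundary of each class is a cycle contained in $c$, so it is $0$ or $c$. Thus $c$ bounds a single class. Every edge of $\widehat P$ lies in finitely many triangles, so only finitely many edge-connected sets of at most $f(\ell)$ triangles contain a given edge. This proves fineness, and hence (2).
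\end{proof}

\subsection{Aspherical cones}\label{s:cones}

\begin{defn}
Let $X$ be a finite connected aspherical complex of dimension $d\geq1$. A \emph{cap} for $X$ is a finite acyclic aspherical complex $F\supseteq X$ of dimension at most $d+1$ such that:
\begin{itemize}
\item $X$ is $\pi_1$-injective in $F$;
\item $\pi_1F$ is hyperbolic relative to $\pi_1X$ together with finitely many subgroups isomorphic to $A$, which we call \emph{marked};
\item the marked subgroups normally generate $\pi_1F$.
\end{itemize}
\end{defn}

We will show that caps always exist. The marked subgroups can be discarded by Theorem \ref{facts}(2); we record them only for the sake of Corollary \ref{cor:nofinite}.

\begin{lem}\label{circle}
The circle has a cap.
\end{lem}
\begin{proof}
Let $A'$ be a second copy of $A$, with $a'$ corresponding to $a$. In the torsion-free hyperbolic group $A*A'$, the subgroup $\langle aa'\rangle$ is maximal cyclic and meets the conjugates of the factors trivially. So $\langle aa'\rangle,A,A'$ is a malnormal family of quasiconvex subgroups. By Theorem \ref{facts}(4), the mapping cylinder of the loop $aa'$ in the wedge of the two presentation complexes is a cap.
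\end{proof}

\subsubsection*{The cone on a subcomplex.}
A complex is \emph{ordered} if its vertices have a partial order that is total on each simplex. We order barycentric subdivisions by dimension. We now define, simultaneously by induction, \emph{model cells} $C_k\supseteq S_k$ and a complex $C(X,Y)$ for each ordered complex $X$ and finite subcomplex $Y$.

Put $C(X,\varnothing)=X\sqcup\{o\}$ and $S_k=C(\Delta^k,\partial\Delta^k)$. To obtain $C(X,Y)$ from $X\sqcup\{o\}$, run through the simplices $\sigma$ of $Y$ in order of increasing dimension $k$, and attach a copy $C_\sigma$ of $C_k$ along
\[
S_\sigma=C(\sigma,\partial\sigma)\cong S_k .
\]
The identification comes from the order on $\sigma$, so the construction is natural for order-preserving embeddings of pairs. The space $S_0$ consists of two points, and $C_0$ is an edge joining them. For $k\geq1$ we take $C_k$ to be a cap for $S_k$. For example, $S_1$ is a circle and $C_1$ is given by Lemma \ref{circle}.

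In the next two lemmas we assume that $C_0,\dots,C_n$ have been chosen, that $X$ is connected and aspherical, and that $Y$ is non-empty and of dimension at most $n$. The first lemma shows in particular that the $(n+1)$-complex $S_{n+1}$ is aspherical, so that it makes sense to ask for $C_{n+1}$.

\begin{lem}\label{cone1}
\begin{enumerate}
\item $C(X,Y)$ is connected and aspherical. If $Y'\subseteq Y$ is non-empty, then $X$ and $C(X,Y')$ are $\pi_1$-injective in it. So is $C(X',Y')$, for any contractible $X'$ with $Y'\subseteq X'\subseteq X$.
\item There is a natural isomorphism $\widetilde H_*(C(X,Y))\cong H_*(X,Y)$.
\item If $Y$ is connected and $\pi_1Y\to\pi_1X$ is onto, then the groups $\pi_1(C_\sigma,o)$ generate $\pi_1C(X,Y)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For $X'$ and $Y'$ as in the statement, we have $C(X,Y')=X\cup_{X'}C(X',Y')$, so
\begin{equation}\label{free}
\pi_1C(X,Y')=\pi_1X*\pi_1C(X',Y').
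\end{equation}
The last assertion therefore follows from the others. We prove these by induction on the number of simplices of $Y$, for all $X$ at once.

If $Y$ is a vertex, then $C(X,Y)\simeq X$. Otherwise, let $Y_0$ be obtained from $Y$ by deleting a maximal simplex $\sigma$. Given $Y'\subsetneq Y$, we may choose $\sigma$ outside $Y'$. If $\sigma$ is a vertex, then $C(X,Y)\simeq C(X,Y_0)\vee S^1$. If not, then
\begin{equation}\label{amalgam}
C(X,Y)=C(X,Y_0)\cup_{S_\sigma}C_\sigma .
\end{equation}
By induction, $S_\sigma=C(\sigma,\partial\sigma)$ is aspherical and $\pi_1$-injective in $C(X,Y_0)$. It is $\pi_1$-injective in $C_\sigma$ by definition, so Whitehead's theorem completes the step.

(2) For any finite $Y$, the complex $C(Y,Y)$ is acyclic. This follows by induction and Mayer--Vietoris, since it is the union of $C(Y_0,Y_0)$ and $C_\sigma$ along $C(\partial\sigma,\partial\sigma)$. Now apply excision to $C(X,Y)=X\cup_YC(Y,Y)$.

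(3) By van Kampen's theorem, it suffices to consider loops in the union of $X$ with the edges $C_v$ for $v\in Y$. Under the hypotheses, the fundamental group of this union is generated by the triangles $S_e$, where $e$ is an edge of $Y$. Each $S_e$ lies in $C_e$.
\end{proof}

\begin{rem}\label{rem:other}
This proof only uses that the model cells are acyclic and aspherical, and that $S_k$ is $\pi_1$-injective in $C_k$ for $k\geq1$.
\end{rem}

\begin{lem}\label{cone2}
Suppose that $\pi_1X$ is finitely generated, and let $\Lambda=\pi_1C(X,Y)$.
\begin{enumerate}
\item $\Lambda$ is hyperbolic relative to $\pi_1X$ and the marked subgroups of the cells $C_\sigma$. The subgroup $\pi_1X$ is malnormal, and every finite subgroup of $\Lambda$ is conjugate into it.
\item For $X',Y'$ as in Lemma \ref{cone1}(1), $\Lambda$ is also hyperbolic relative to the two subgroups $\pi_1X$ and $\pi_1C(X',Y')$.
\end{enumerate}
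\end{lem}
\begin{proof}
Each step in the proof of Lemma \ref{cone1}(1) replaces a group $\Lambda_0$ by $\Lambda_0*\bZ$ or by the amalgam given by \eqref{amalgam}. By Theorem \ref{facts}(2,3), the new group is hyperbolic relative to $\Lambda_0$ and the new marked subgroups. The new vertex group is torsion-free, and the edge group is malnormal in it. The action on the Bass--Serre tree then shows that $\Lambda_0$ is malnormal and contains a conjugate of each finite subgroup. Iterating from $\pi_1X$ gives (1). Iterating from $\pi_1C(X,Y')$, discarding marked subgroups and using \eqref{free} gives (2).
\end{proof}

\subsection{Capping a homology sphere}\label{s:sphere}

Fix $d\geq2$ and suppose that $C_0,\dots,C_{d-1}$ have been chosen. Write $\Delta=\sd\Delta^d$ and
\[
\Sigma=C(\Delta,\partial\Delta).
\]
By Lemmas \ref{cone1} and \ref{cone2}, this is a finite aspherical $d$-complex with the homology of $S^d$ and with hyperbolic fundamental group. Fix a generator $[\Sigma]$ of $H_d(\Sigma)$. Transposing two vertices of $\Delta^d$ gives an order-preserving reflection $\rho$ of $\Delta$, which exchanges two halves $\Delta_+$ and $\Delta_-$ meeting in a $(d-1)$-ball $\Delta_0$. It induces an involution of $\Sigma$, also written $\rho$, with $\rho_*[\Sigma]=-[\Sigma]$.

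For a finite connected aspherical $d$-complex $X$, put
\[
X^\sharp=C(\sd X,\sd(X^{(d-1)})).
\]
Each $d$-simplex $c$ of $X$ gives a $\pi_1$-injective copy $\Sigma_c=C(\sd c,\sd\partial c)$ of $\Sigma$ in $X^\sharp$. By Lemma \ref{cone1}(2),
\begin{equation}\label{basis}
\widetilde H_*(X^\sharp)=H_d(X^\sharp)=\bigoplus_c\bZ[\Sigma_c].
\end{equation}
By Lemma \ref{cone1}(3), the marked subgroups of the cells of $X^\sharp$ normally generate $\pi_1X^\sharp$.

The aim of this subsection is to construct a cap for $\Sigma$.

\subsubsection*{A supply of relations.}

\begin{lem}\label{supply}
There are a finite connected aspherical $d$-complex $P$, an integer $r\geq2$, an embedding $f_\infty\colon\Sigma\to P$, and embeddings $f_{c,1},\dots,f_{c,r}\colon\Sigma\to P$ for each $d$-simplex $c$ of $P$, such that:
\begin{enumerate}
\item $\pi_1P$ is hyperbolic relative to the family of images of $\pi_1\Sigma$ under $f_\infty$ and all the $f_{c,i}$;
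\item $\sum_{i=1}^r(f_{c,i})_*[\Sigma]=0$ in $H_d(P)$ for each $c$.
\end{enumerate}
\end{lem}
\begin{proof}
Triangulate $\Sigma$ as a flag complex, with $N$ simplices of dimension $d$, and choose $q$ with $2^q>(q+1)^N$. Proposition \ref{overlap} gives a complex $P_1$ that is a union of $m$ copies of $\Sigma$ and has $mN/q$ simplices of dimension $d$. For each of the $2^m$ subsets of these copies, add up their fundamental cycles. The coefficient of a given $d$-simplex in this sum depends only on how many of the $q$ copies containing it were chosen. So there are at most $(q+1)^{mN/q}<2^m$ different sums, and two subsets have the same sum.

Subtracting gives a relation with coefficients $\pm1$ among $r\geq1$ distinct copies. In fact $r\geq2$, since each copy is a retract of $P_1$. Precomposing with $\rho$ where the sign is negative, we get embeddings $g_1,\dots,g_r\colon\Sigma\to P_1$ onto distinct copies with $\sum_i(g_i)_*[\Sigma]=0$.

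Now apply Proposition \ref{overlap} to $\sd P_1$, taking for $q$ twice the number of its $d$-simplices. The resulting complex $P$ has twice as many copies of $P_1$ as it has $d$-simplices. Assign a different copy of $P_1$ to each $d$-simplex $c$, and let $f_{c,i}$ be the map $g_i$ into that copy. Let $f_\infty$ be the map $g_1$ into an unused copy. Then (2) holds by construction. Statement (1) follows from Theorem \ref{facts}(2), on discarding the unused copies of the hyperbolic group $\pi_1\Sigma$.
\end{proof}

\subsubsection*{A sphere with $r+1$ holes.}

\begin{lem}\label{book}
There are a finite aspherical $d$-complex $\Theta$ and embeddings $j_0,\dots,j_r\colon\Sigma\to\Theta$ such that:
\begin{enumerate}
\item $\pi_1\Theta$ is hyperbolic, each $j_i$ is $\pi_1$-injective with malnormal quasiconvex image, and these images generate $\pi_1\Theta$;
\item $\widetilde H_*(\Theta)$ is concentrated in degree $d$, where it is generated by the classes $(j_i)_*[\Sigma]$, subject only to the relation that their sum is zero.
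\end{enumerate}
\end{lem}
\begin{proof}
Let $M$ be the union of copies $M_i$ of $\Delta_+$, for $i\in\bZ/(r+1)$, glued along $\Delta_0$. It is contractible. Let $M'\subseteq M$ be the union of the copies of $\Delta_+\cap\partial\Delta$, which is connected since $d\geq2$. Put $\Theta=C(M,M')$. Map $\Delta_+$ to $M_i$ identically and $\Delta_-$ to $M_{i+1}$ via $\rho$. This is an order-preserving embedding $(\Delta,\partial\Delta)\to(M,M')$, and we let $j_i$ be the induced map. Statement (1) follows from Lemmas \ref{cone1} and \ref{cone2} and Theorem \ref{facts}(1).

The space $M$ is obtained from $M'$ by attaching the $(d-1)$-cell $\Delta_0$ and the $d$-cells $M_i$, each with relative boundary $\Delta_0$. So $H_*(M,M')$ is concentrated in degree $d$ and consists of the chains $\sum n_iM_i$ with $\sum n_i=0$. The class $(j_i)_*[\Sigma]$ corresponds to $M_i-M_{i+1}$, which gives (2).
\end{proof}

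\subsubsection*{The graph of spaces.}
Take $P$ from Lemma \ref{supply}. For each $d$-simplex $c$ of $P$, let $f_{c,0}\colon\Sigma\to P^\sharp$ be an identification with $\Sigma_c$, and take a copy $\Theta_c$ of $\Theta$. Let $W$ be the graph of spaces with vertex spaces $P^\sharp$ and the $\Theta_c$, and with one cylinder $\Sigma\times[0,1]$ for each pair $(c,i)$ with $0\leq i\leq r$, attached by
\[
P^\sharp\xleftarrow{\ f_{c,i}\ }\Sigma\xrightarrow{\ j_i\ }\Theta_c .
\]
All edge maps are $\pi_1$-injective, so $W$ is a finite aspherical complex of dimension $d+1$. Let $\mathcal G$ be its underlying graph.

\begin{lem}\label{Whom}
The projection $W\to\mathcal G$ induces an isomorphism on homology.
\end{lem}
\begin{proof}
All vertex and edge spaces have reduced homology concentrated in degree $d$. By the Mayer--Vietoris sequence of a graph of spaces, it suffices to prove that
\[
\bigoplus_{c,i}H_d(\Sigma)\longrightarrow H_d(P^\sharp)\oplus\bigoplus_cH_d(\Theta_c)
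\]
is an isomorphism. By Lemma \ref{book}(2), the second component is onto, and its kernel is free with one generator for each $c$, namely the sum over $i$ of the classes $[\Sigma]$. The first component sends this generator to $[\Sigma_c]+\sum_{i=1}^r(f_{c,i})_*[\Sigma]=[\Sigma_c]$. By \eqref{basis}, it maps the kernel isomorphically onto $H_d(P^\sharp)$.
\end{proof}

\begin{lem}\label{Whyp}
The group $\pi_1W$ is hyperbolic relative to the family $\mathcal F$ consisting of $(f_\infty)_*\pi_1\Sigma$ and the marked subgroups of $\pi_1P^\sharp$.
\end{lem}
\begin{proof}
Write $R_{c,i}=(f_{c,i})_*\pi_1\Sigma$. By Lemmas \ref{supply}(1) and \ref{cone2}(1), the torsion-free group $\pi_1P^\sharp$ is hyperbolic relative to $\mathcal F$ together with the $R_{c,i}$ for $i\geq1$. In particular it is hyperbolic. By Lemma \ref{cone2}(2), for each $c$ it is also hyperbolic relative to $\pi_1P$ and $R_{c,0}$. Hence all of these subgroups are quasiconvex, and:
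\begin{itemize}
\item[(a)] $\mathcal F$ and the $R_{c,i}$ with $i\geq1$ together form a malnormal family in $\pi_1P^\sharp$;
\item[(b)] conjugates of $R_{c,0}$ meet conjugates of $R_{c',i}\leq\pi_1P$ trivially, for all $c,c'$ and all $i\geq1$.
\end{itemize}

The Bass--Serre tree of $W$ is bipartite, with \emph{$P$-vertices} and \emph{$\Theta$-vertices}. Call an edge a \emph{$0$-edge} if it lies over some $(c,0)$. Let $1\neq x\in\pi_1W$. By (a) and (b), if $x$ fixes two edges at a $P$-vertex, then both are $0$-edges. Since $(j_0)_*\pi_1\Sigma$ is malnormal in $\pi_1\Theta$, the element $x$ cannot fix two $0$-edges at a $\Theta$-vertex.

A segment of length $5$ has two interior $P$-vertices at distance $2$. If $x$ fixed the segment, both edges between these vertices would be $0$-edges, which is impossible. So Theorem \ref{facts}(5) applies. It shows that $\pi_1W$ is hyperbolic and that $\pi_1P^\sharp$, and hence each member of $\mathcal F$, is quasiconvex in it.

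By Theorem \ref{facts}(4), it remains to prove that $\mathcal F$ is malnormal in $\pi_1W$. Suppose that $1\neq x\in H\cap gH'g^{-1}$ with $H,H'\in\mathcal F$. Let $u$ be the $P$-vertex stabilised by $\pi_1P^\sharp$, so that $x$ fixes the segment from $u$ to $gu$. Suppose that $gu\neq u$. By (a), the first and last edges of the segment are $0$-edges. So are the edges at its interior $P$-vertices. Thus all its edges are $0$-edges, which is impossible at the first $\Theta$-vertex. Hence $g\in\pi_1P^\sharp$, and (a) shows that $H$ and $H'$ are the same member of $\mathcal F$ and that $g\in H$.
\end{proof}

\begin{prop}\label{sphere}
The complex $\Sigma$ has a cap.
\end{prop}
\begin{proof}
Choose loops $w_1,\dots,w_b$ in $W$ that project to a free basis of $\pi_1\mathcal G$; they have infinite order. Form $F$ by attaching a copy of $C_1$ to each $w_j$ along $S_1$, and embed $\Sigma$ into $F$ by $f_\infty$. Then $F$ is finite, aspherical and of dimension $d+1$, and $\Sigma$ is $\pi_1$-injective. Attaching $C_1$ has the same effect on homology as attaching a disc, so $F$ is acyclic by Lemma \ref{Whom}. By Lemma \ref{Whyp} and Theorem \ref{facts}(2,3), $\pi_1F$ is hyperbolic relative to $\pi_1\Sigma$ and the marked subgroups coming from $P^\sharp$ and from the new copies of $C_1$.

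Killing the marked subgroups of $\pi_1P^\sharp$ kills $\pi_1P^\sharp$. It therefore kills all edge groups of $W$, and hence each $\pi_1\Theta_c$ by Lemma \ref{book}(1). What remains of $\pi_1W$ is $\pi_1\mathcal G$, which is generated by the $w_j$. Killing the remaining marked subgroups kills the new copies of $\pi_1C_1$, which contain the $w_j$. So the marked subgroups normally generate $\pi_1F$.
\end{proof}

\subsection{The embedding theorems}\label{s:proofs}

We can now close the induction.

\begin{thm}\label{caps}
Every finite connected aspherical complex $X$ of dimension $d\geq1$ has a cap. In particular, model cells $C_k$ exist for all $k$.
\end{thm}
\begin{proof}
The cells $C_0$ and $C_1$ exist by Lemma \ref{circle}. If $d=1$, then $C(X,X)$ is a cap by Lemmas \ref{cone1} and \ref{cone2}.

Let $d\geq2$. By induction we may choose $C_0,\dots,C_{d-1}$, so Proposition \ref{sphere} gives a cap for $\Sigma$. Attach a copy of it to $X^\sharp$ along each $\Sigma_c$. The result is finite, aspherical and of dimension at most $d+1$, and it contains $X$ as a $\pi_1$-injective subcomplex. It is acyclic by \eqref{basis}. By Lemma \ref{cone2}(1) and Theorem \ref{facts}(2,3), its fundamental group is hyperbolic relative to $\pi_1X$ and the marked subgroups of $X^\sharp$ and of the attached caps. This group is generated by the fundamental groups of these pieces, each of which is normally generated by its marked subgroups.
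\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The case $d=0$ is trivial. Otherwise take a cap for a finite $d$-dimensional simplicial classifying space of $G$, and discard the marked subgroups.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
A torsion-free hyperbolic group is of type $F$, so Theorems \ref{A} and \ref{facts}(1,2) give the required embedding. Applying this to fundamental groups of closed hyperbolic manifolds gives the last assertion.

Conversely, we show that an acyclic hyperbolic group $\Gamma$ is torsion-free. It has a cocompact classifying space for proper actions \cite{MS}. For such groups, L\"uck \cite[Theorem 0.1]{Luc} proved that $K^0(B\Gamma)\otimes\bQ$ has a direct factor $H^0(BC_\Gamma(g);\bQ_p)=\bQ_p$ for each conjugacy class of non-trivial elements $g$ of $p$-power order. Acyclicity gives $K^0(B\Gamma)=\bZ$, so there are no such elements.
\end{proof}

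\subsubsection*{Prescribing the homology.}

\begin{proof}[Proof of Theorem \ref{B}]
After subdividing the simplices outside $X$, we may assume that $X$ is a full subcomplex. List the other vertices as $v_1,\dots,v_m$, and let $Y_i$ be the full subcomplex on the vertices of $X$ and $v_1,\dots,v_i$. Choose the list so that each $Y_i$ is connected. Then $Y_i=Y_{i-1}\cup(v_i*L_i)$, where $L_i\subseteq Y_{i-1}$ is finite, non-empty and of dimension less than $n$.

We construct aspherical complexes $T_i$, each a union of finite acyclic subcomplexes $T(\sigma)$ indexed by the simplices $\sigma$ of $Y_i$, such that
\[
\dim T(\sigma)\leq\dim\sigma\quad\text{and}\quad T(\sigma)\cap T(\tau)=T(\sigma\cap\tau),
\]
where $T(\varnothing)=\varnothing$. For a subcomplex $Z$, write $T(Z)=\bigcup_{\sigma\subseteq Z}T(\sigma)$. Start with $T_0=X$ and $T(\sigma)=\sigma$. Given $T_{i-1}$, choose an ordered triangulation in which the $T(\sigma)$ are subcomplexes, and set
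\[
T_i=C(T_{i-1},T(L_i)),\qquad T(v_i)=\{o\},\qquad T(v_i*\sigma)=C(T(\sigma),T(\sigma))\quad(\sigma\subseteq L_i).
\]
The new subcomplexes are acyclic by the proof of Lemma \ref{cone1}(2), and their dimensions and intersections are as required. Put $T=T_m$. By Lemmas \ref{cone1}(1) and \ref{cone2}(1) and Theorem \ref{facts}(2), $T$ is aspherical and satisfies (2).

Simplices are contractible, so by induction on dimension the identity of $X$ extends to a map $t\colon T\to Y$ with $t(T(\sigma))\subseteq\sigma$. A local system on $Y$ pulls back to a constant system on the acyclic complex $T(\sigma)$, so $T(\sigma)\to\sigma$ is a homology isomorphism with these coefficients. Mayer--Vietoris and induction on the number of simplices give the same for $T(Z)\to Z$ whenever $Z$ is finite. Passing to the direct limit gives (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Assume (1), and let $X$ be a simplicial classifying space for $G$. Attach finitely many $2$-cells to kill $G$. The result is simply connected with finitely generated total homology, so it receives a homotopy equivalence from a finite complex. The mapping cone $Y$ of this map is contractible and can be triangulated with finitely many simplices outside $X$. Theorem \ref{B} now gives (2) with $\Gamma=\pi_1T$. Since $T$ has finitely many cells outside $X$, the group $\Gamma$ is of type $F_n$ whenever $G$ is.

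Assume (2), and choose classifying spaces $X\subseteq B$ for $G\leq\Gamma$. In the universal cover of $B$, cone off each component of the preimage of $X$. The resulting $\Gamma$-complex $Z$ is contractible, and its stabilisers are trivial or conjugate to $G$. By malnormality, each non-trivial subgroup of a conjugate of $G$ fixes exactly one point. Finite subgroups are conjugate into $G$, so $Z$ is a classifying space for the family of subgroups that are finite or conjugate into $G$. Mart\'inez-Pedroza and Przytycki \cite[Theorem 1.1]{MP} proved that this classifying space has a cocompact model when $\Gamma$ is hyperbolic relative to $G$. Hence $Z/\Gamma\simeq B/X$ has finitely generated total homology. Since $B$ is acyclic, $\widetilde H_{i+1}(B/X)\cong\widetilde H_i(G)$, and (1) follows.
\end{proof}

\subsubsection*{Removing finite quotients.}

Higman's group has no non-trivial finite quotients \cite{Hig}, and its presentation complex $J$ is a finite acyclic aspherical $2$-complex \cite{DV}. We combine it with the product trick of \cite{BDH}.

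\begin{lem}\label{U}
The group $A$ embeds into an acyclic group $U$ of type $F$ with no non-trivial finite quotients.
\end{lem}
\begin{proof}
In this proof only, let $C_1$ be the mapping cylinder of an essential loop in $J$, and take $d=2$. Lemma \ref{cone1} and \eqref{basis} still hold, by Remark \ref{rem:other}. The complex $\Sigma$ is the double of the acyclic complex $B=C(\Delta_+,\Delta_+\cap\partial\Delta)$ along the $\pi_1$-injective circle $Q=C(\Delta_0,\Delta_0\cap\partial\Delta)$. The complex $F=B\cup_Q(Q\times J)$ is finite, acyclic and aspherical.

Choose $1\neq h\in\pi_1J$. It centralises $\pi_1Q$ and does not belong to it. By the normal form theorem for amalgams, the identity on the first factor and conjugation by $h$ on the second define an injection
\[
\pi_1\Sigma=\pi_1B*_{\pi_1Q}\pi_1B\longrightarrow\pi_1F .
\]
Realise this by a map $\Sigma\to F$. Let $X$ be a triangulated presentation complex of $A$, and attach the mapping cylinder of $\Sigma\to F$ to $X^\sharp$ along each $\Sigma_c$. The result is finite, aspherical and, by \eqref{basis}, acyclic. Its fundamental group $U$ contains $A$. By Lemma \ref{cone1}(3), both $\pi_1X^\sharp$ and $\pi_1B$ are generated by copies of Higman's group. Hence so is $U$, which therefore has no non-trivial finite quotients.
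\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nofinite}]
Let $G$ be of type $F$, and let $\Gamma_0$ be the fundamental group of a cap for a finite classifying space of $G$ of positive dimension. Form $\Gamma$ by amalgamating $\Gamma_0$ with a copy of $U$ along each marked subgroup. All vertex and edge groups of this finite tree of groups are acyclic and of type $F$, so $\Gamma$ is too. By Theorem \ref{facts}(3), $\Gamma$ is hyperbolic relative to $G$ and the copies of $U$, so $G$ is malnormal and undistorted. A homomorphism from $\Gamma$ to a finite group kills each copy of $U$, and hence each marked subgroup. These normally generate $\Gamma_0$, so the homomorphism is trivial.
\end{proof}

\end{document}
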